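\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Restriction bounds on compact flat manifolds]
{Uniform restriction bounds for eigenfunctions on compact flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L^2$-normalized eigenfunctions of a compact flat manifold have uniformly bounded $L^2$-norms over any compact hypersurface with definite second fundamental form. For these hypersurfaces this establishes, in every dimension, the upper bound conjectured by Bourgain and Rudnick, who treated dimensions two and three. We also obtain bounds for quasimodes with spectral windows of any width between $\la^{-1}$ and $1$. These are sharp on every flat torus, and for narrow windows they are saturated by Knapp examples along periodic geodesics.
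\end{abstract}

\maketitle

\section{Introduction and main results}

One can test how strongly an eigenfunction concentrates by restricting it to a hypersurface. Let $M$ be a compact Riemannian manifold of dimension $n\ge2$, and let $\Sigma\subset M$ be a compact smooth hypersurface, possibly with boundary. We call $\Sigma$ \emph{curved} if its second fundamental form is definite at every point. For $0<\delta\le1$ let
\begin{equation}\label{1.1}
V_{[\la,\la+\delta]}=\text{span}\,\{e_\mu:\ -\Delta e_\mu=\mu^2e_\mu,\ \la\le\mu\le\la+\delta\}.
\end{equation}
By the work of Tataru~\cite{Tataru}, Burq, G\'erard and Tzvetkov~\cite{BGT} and Hu~\cite{Hu}, for $\la\ge1$ and $\Phi\in V_{[\la,\la+1]}$ one has
\begin{equation}\label{1.2}
\|\Phi\|_{L^2(\Sigma)}\lesssim
\begin{cases}
\la^{1/4}\|\Phi\|_{L^2(M)}&\text{for any }\Sigma,\\
\la^{1/6}\|\Phi\|_{L^2(M)}&\text{if }\Sigma\text{ is curved}.
\end{cases}
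\end{equation}
Spherical harmonics show that these exponents cannot be lowered in general.

On the torus ${\mathbb T}^n=\R^n/2\pi\Z^n$ much more is expected. Bourgain and Rudnick \cite{BR1}, \cite{BR2} conjectured that for real analytic $\Sigma$ all eigenfunctions satisfy
\begin{equation}\label{1.3}
\|e_\la\|_{L^2(\Sigma)}\le C_\Sigma\|e_\la\|_{L^2(M)},
\end{equation}
and that the reverse inequality holds for large $\la$ if the curvature of $\Sigma$ does not vanish. They proved both inequalities for analytic hypersurfaces of nonvanishing curvature when $n=2,3$. For $n\ge4$ and curved $\Sigma$ they obtained a bound $O(\la^{\rho_n})$ with an exponent $\rho_n<1/6$.

Since then, Huang and Zhang~\cite{HZ} and Zhang and Zhu~\cite{ZZ} have obtained restriction estimates on tori by counting lattice points in spherical regions. Burq, Germain, Sorella and Zhu~\cite{BGSZ} proved the analog of \eqref{1.3} for measures whose Fourier coefficients are $O(|k|^{2-n-\e})$. Surface measures decay too slowly for this criterion when $n\ge3$, and \eqref{1.3} for $n\ge4$ is one of the open questions listed in \cite{BGSZ}. We know of no earlier uniform bound for curved hypersurfaces in these dimensions. Our main result provides one.

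\begin{theorem}\label{thm1}
Let $M$ be a compact flat manifold of dimension $n\ge2$ and let $\Sigma\subset M$ be a compact smooth curved hypersurface. Then \eqref{1.3} holds for all eigenfunctions of $M$, with a constant that does not depend on the eigenvalue.
\end{theorem}

By orthogonality in time, this also gives the trace estimate
$$
\int_0^{2\pi}\int_\Sigma|e^{it\Delta}f|^2\,d\sigma\,dt\le C_\Sigma\|f\|^2_{L^2({\mathbb T}^n)}
$$
for the Schr\"odinger equation, with no loss of derivatives.

Theorem~\ref{thm1} is the case $\delta=\la^{-1}$ of a result for all windows. As in \cite{HS}, we write $F=\Theta(G)$ if $F=O(G)$ but $F$ is not $o(G)$.

\begin{theorem}\label{thm2}
Let $M$ and $\Sigma$ be as above. Then for $\la\ge1$ and $\la^{-1}\le\delta\le1$
\begin{multline}\label{1.4}
\sup\bigl\{\|\Phi\|_{L^2(\Sigma)}:\ \Phi\in V_{[\la,\la+\delta]},\ \|\Phi\|_{L^2(M)}\le1\bigr\}
\\
=O\bigl((\la\delta)^{1/8}+\la^{1/6}\delta^{1/2}\bigr).
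\end{multline}
Moreover, suppose that $M$ is a flat torus, that $\delta=\delta(\la)$ is nonincreasing and that $\la\,\delta(\la)$ is nondecreasing. Then \eqref{1.4} holds with $\Theta$ in place of $O$.
\end{theorem}

A related description of concentration on flat manifolds was given by Huang and Sogge~\cite{HS}. Building on an example of Germain and Rydin Myerson~\cite{GM}, they showed that the extremal quasimodes for $L^1$-norms and for $L^2$-norms over tubes are Knapp examples. These fill a tube of radius $(\la\delta)^{-1/2}$ about a periodic geodesic. If the geodesic has direction $v_0$, then on the covering torus they have the form
\begin{equation}\label{1.5}
e^{is\,x\cdot v_0}F(\pi x),\qquad \pi:\R^n\to v_0^\perp\ \text{ the orthogonal projection}.
\end{equation}
Such modes account for the first term in \eqref{1.4}, which dominates when $\delta\le\la^{-1/9}$. Functions of the same form also appear in the proof of the upper bound, as we now explain.

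We split an eigenfunction according to the angle $\alpha$ at which it meets $\Sigma$. For each dyadic $\alpha$ we regard it as a quasimode with the window $\delta=(\la\alpha^2)^{-1}$, for which the Knapp tubes have radius $\alpha$. This yields an $O(1)$ bound for each angle, and hence \eqref{1.3} with a logarithmic loss. To remove the loss we look at the direction of propagation. If it is not too close to that of a short periodic geodesic, then rays that graze $\Sigma$ seldom graze it again, and the bound improves. Otherwise the function is a sum of relatively few terms of the form \eqref{1.5}. Their profiles $F$ are quasimodes in dimension $n-1$, and the silhouette of $\Sigma$ is again curved, so we can use induction on the dimension.

Several ingredients have a long history. Decompositions by the angle of incidence appear in Tacy~\cite{Tacy} and Galkowski~\cite{Galk}. Majorizing a thin spectral window and applying Poisson summation is the classical method of Landau and Hlawka~\cite{Hlawka}; see also \cite{BSSY}. Non-recurrence of geodesics was used to improve eigenfunction bounds in \cite{SZ} and \cite{CG}, and induction on the dimension along rational subspaces was used in \cite{Connes} and \cite{AM}.

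In \S2 we reduce the upper bounds to an estimate on the submanifold of $\Sigma$ where a given direction is tangent, and in \S3 we prove this estimate. The $\Theta$-bounds are proved in \S4. In \S5 we discuss the parts of the conjecture that we do not settle, namely the lower bound and hypersurfaces that are not curved in our sense.

\section{Reduction to shadow boundaries}

The induction requires a statement that is uniform over lattices and their translates. Let $\cV(\la,E)$ be the set of all sums
\begin{equation}\label{2.1}
f(x)=\sum_{\substack{\xi\in\Lambda+\xi_*\\ \la^2\le|\xi|^2\le\la^2+E}}c_\xi e^{ix\cdot\xi},
\qquad \|f\|^2=\sum|c_\xi|^2,
\end{equation}
where $\xi_*\in\R^n$ is arbitrary and $\Lambda\subset\R^n$ is any lattice whose nonzero vectors have length at least one. This class and the norm $\|f\|$ are invariant under rigid motions. Since the frequencies are separated,
\begin{equation}\label{2.2}
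\int_{|x-x_0|\le1}|f|^2\,dx\lesssim\|f\|^2,\qquad x_0\in\R^n.
\end{equation}

Write $x=(x',x_n)$, and let $g\in C^\infty(\R^{n-1})$ satisfy
\begin{equation}\label{2.3}
g(0)=0,\quad\nabla g(0)=0,\quad g''\ge\kappa I,\quad|\partial^\beta g|\le C_\beta\ \text{ for }|\beta|\ge2,
\end{equation}
where $\kappa>0$. Put $\Sigma_g=\{(x',g(x')):|x'|\le r_0\}$, where $r_0>0$ is sufficiently small in terms of $n$, $\kappa$ and the $C_\beta$. In \S\S2--3 implicit constants depend only on these quantities. If $n=1$, then $\Sigma_g$ is a point.

\begin{proposition}\label{main}
Let $n\ge1$, $\la\ge0$ and $1\le E\le\max(1,\la)$. Then
\begin{equation}\label{2.4}
\|f\|_{L^2(\Sigma_g)}\lesssim\bigl(E^{1/8}+(1+\la)^{-1/3}E^{1/2}\bigr)\|f\|,\qquad f\in\cV(\la,E).
\end{equation}
\end{proposition}

Let us first see why this gives \eqref{1.4}. A compact curved hypersurface in $\R^n$ is covered by finitely many rigid copies of sets $\Sigma_g$. Indeed, a local graphing function can be glued to its quadratic Taylor polynomial to achieve \eqref{2.3}. So \eqref{2.4} holds for any such hypersurface. The constant is uniform over families that are uniformly smooth and uniformly curved.

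By Bieberbach's theorem (see \cite{Charlap}), $M$ is finitely covered by a flat torus, to which we lift $\Phi$ and $\Sigma$. After a fixed dilation, $\Phi$ is a sum of $O(1)$ orthogonal functions of the form \eqref{2.1} with $E\approx\la\delta$. Thus \eqref{2.4} implies \eqref{1.4}, and with it Theorem~\ref{thm1}.

If $\la$ is bounded, then $f$ has $O(1)$ terms. If $n=1$, it also has $O(1)$ terms, since $\la\le|\xi|\le\la+1$. In these cases \eqref{2.4} is trivial. From now on, $n\ge2$ and $\la$ is large.

We next describe where a direction is tangent to the graph. Fix $c_1$ with $|\nabla g(x')|\le c_1|x'|$, and let $v$ be a unit vector with
\begin{equation}\label{2.5}
|v_n|\le3c_1r_0 .
\end{equation}
Rotate the $x'$ variables so that $v=(v_1,0,\dots,0,v_n)$ with $v_1>0$. Put $\mu=v_n/v_1$ and $x'=(x_1,u)$, $u\in\R^{n-2}$. By \eqref{2.3}, the equation $\partial_1g(x_1,u)=\mu$ has a unique solution $x_1=\gamma(u)$. The \emph{shadow boundary} in the direction $v$ is parameterized by
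$$
X(u)=\bigl(\gamma(u),\,u,\,g(\gamma(u),u)\bigr).
$$
If $n=2$ it is a point, and integration in $u$ means evaluation. Let $\rho(R,E)$ be the smallest constant such that
\begin{equation}\label{2.6}
\int_{|u|\le3r_0}|f(X(u))|^2\,du\le\rho(R,E)\,\|f\|^2
\end{equation}
for all $v$ as in \eqref{2.5} and all $f\in\cV(\la,E)$ whose frequencies lie in
\begin{equation}\label{2.7}
\{\xi:\ \xi\cdot v>0,\ \dist(\xi,\R v)\le R\}.
\end{equation}
Proposition~\ref{main} follows from the next two results.

\begin{lemma}\label{red}
If $f\in\cV(\la,E)$ and $1\le E\le\la$, then
\begin{equation}\label{2.8}
\|f\|_{L^2(\Sigma_g)}\lesssim\Bigl(1+\sum_R\bigl(R^{-1/2}\rho(R,E)\bigr)^{1/2}\Bigr)\|f\|,
\end{equation}
where $R$ runs over the powers of $4$ in $[1,\la^{2/3}]$.
\end{lemma}

\begin{proposition}\label{shadow}
Let $1\le R\le\la^{2/3}$ and $1\le E\le\la$. Then
\begin{equation}\label{2.9}
\rho(R,E)\lesssim\la^{-1}R\max(R,E)+\min\bigl(R,\ \max(R,E)^{1/2}\bigr).
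\end{equation}
Moreover, if Proposition~\ref{main} holds in dimension $n-1$, then
\begin{equation}\label{2.10}
\rho(R,1)\lesssim R^{1/2}\,\e(R)^{\frac1{6n+24}},\qquad\e(R)=\max\bigl(R^{-1},\,R^{3/2}/\la\bigr).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{main}]
We use induction on $n$, so that \eqref{2.10} is available. If $R\le E$, then by \eqref{2.9}
$$
R^{-1/2}\rho(R,E)\lesssim R^{1/2}E/\la+\min\bigl(R^{1/2},(E/R)^{1/2}\bigr).
$$
These $R$ contribute $O(\la^{-1/3}E^{1/2}+E^{1/8})$ to the sum in \eqref{2.8}.

If $R>E$, then \eqref{2.9} gives $\rho(R,E)\lesssim R^{1/2}$. We can also divide $[\la^2,\la^2+E]$ into $O(E)$ unit intervals and apply \eqref{2.10} to each, using the Cauchy--Schwarz inequality. Hence
$$
R^{-1/2}\rho(R,E)\lesssim\min\bigl(1,\ E\,\e(R)^{\frac1{6n+24}}\bigr).
$$
The numbers $\e(R)$ decay geometrically away from both ends of $[1,\la^{2/3}]$. So these $R$ contribute $O(\log 2E)=O(E^{1/8})$.
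\end{proof}

\begin{proof}[Proof of Lemma~\ref{red}]
Let $\nu(x')$ be the upward unit normal to the graph, and let $A$ be a large constant. We make a Whitney decomposition in the variables $(x',\omega)$, where $\omega=\xi/\la$.

Cover $\{|x'|\le r_0\}\times\{|\omega|\le2\}$ by the dyadic cubes $Q\times\tau$ of side $\alpha_0$ that meet it, where $4\le A\alpha_0<8$. Subdivide a cube of side $\alpha$ whenever $\alpha\ge2\la^{-1/3}$ and $|\omega\cdot\nu(x')|<A\alpha$ at its center, and continue until the process stops. All the initial cubes are subdivided. If $A$ is large, a final cube of side $\alpha$ has $\alpha\ge\la^{-1/3}$ and $Q\subset\{|x'|\le2r_0\}$, and on it
\begin{equation}\label{2.11}
|\omega\cdot\nu(x')|\le3A\alpha,\qquad\text{while}\quad
|\omega\cdot\nu(x')|\ge A\alpha/2\ \text{ if }\alpha\ge2\la^{-1/3}.
\end{equation}
Write $\tau\sim Q$ if $Q\times\tau$ is a final cube. Let $f_Q$ be the part of $f$ with $\xi/\la\in\bigcup_{\tau\sim Q}\tau$, and let $\Sigma_Q$ be the part of the graph above $Q$. Then
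\begin{equation}\label{2.12}
\|f\|_{L^2(\Sigma_g)}\le\sum_\alpha\Bigl(\sum_{Q\text{ of side }\alpha}\|f_Q\|_{L^2(\Sigma_Q)}^2\Bigr)^{1/2}.
\end{equation}

Fix $Q$ of side $\alpha$ and center $x_Q$. For the moment, use orthonormal coordinates centered at $(x_Q,g(x_Q))$ with last axis $\nu(x_Q)$. Then $\Sigma_Q$ lies in a graph $x_n=G(x')$, $|x'|\lesssim\alpha$, where $G$ has bounded derivatives and $G(0)=0$, $\nabla G(0)=0$. Let $\phi_Q(x)=\phi(x'/\alpha,x_n/\alpha^2)$. Here $\phi$ is a Schwartz function, with Fourier transform supported in the unit ball, chosen so that $|\phi_Q|\ge1$ on $\Sigma_Q$. We claim that
\begin{equation}\label{2.13}
\|f_Q\|^2_{L^2(\Sigma_Q)}\lesssim\alpha^{-2}\|\phi_Qf_Q\|^2_{L^2(\R^n)}.
\end{equation}

By \eqref{2.11} and $\alpha^{-2}\le\alpha\la$, on the Fourier support of $\phi_Qf_Q$ we have $|\xi_n|\lesssim\alpha\la$ and $|\xi|^2=\la^2+O(\la/\alpha)$. If $\alpha\ge2\la^{-1/3}$, we also have $|\xi_n|\ge A\alpha\la/4$ there. In that case we treat the two signs of $\xi_n$ separately, as we may by orthogonality. Call the resulting support $\Omega$. If $\zeta=\xi-\tilde\xi$ with $\xi,\tilde\xi\in\Omega$, then
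\begin{equation}\label{2.14}
|\zeta_n|\le6(A\alpha)^{-1}|\zeta'|+O(\alpha^{-2}).
\end{equation}
For $\alpha\ge2\la^{-1/3}$ this follows from $|\xi_n^2-\tilde\xi_n^2|\le3\la|\zeta'|+O(\la/\alpha)$. For the smallest $\alpha$ it holds because $\alpha\la\lesssim\alpha^{-2}$.

We have $|\nabla G|\le C\alpha$ for $|x'|\lesssim\alpha$, with $C$ independent of $A$. Thus for large $A$, \eqref{2.14} gives $|\zeta_n\nabla G|\le|\zeta'|/2+O(\alpha^{-1})$ and $\alpha^2|\zeta_n|\lesssim1+\alpha|\zeta'|$. Integration by parts then shows that, for a fixed bump function $\chi$,
$$
\Bigl|\int\chi(x'/\alpha)\,e^{i(x'\cdot\zeta'+G(x')\zeta_n)}\,dx'\Bigr|\lesssim\alpha^{n-1}(1+\alpha|\zeta'|)^{-n}.
$$
By \eqref{2.14}, each vertical line meets $\Omega$ in a set of length $O(\alpha^{-2})$. Schur's test on $L^2(\Omega)$ now yields \eqref{2.13}.

For the boundedly many $\alpha$ that exceed a small constant, \eqref{2.13} and \eqref{2.2} bound the corresponding terms of \eqref{2.12} by $O(\|f\|)$. So let $\alpha$ be small, and put $R=\alpha^{-2}\le\alpha\la$. Divide each cube $\la\tau$ into congruent cubes $\theta$ of diameter between $R/2$ and $R$. Let $f_\theta$ be the part of $f$ with frequencies in $\theta$, and write $\theta\sim Q$ if $\theta\subset\la\tau$ for some $\tau\sim Q$. Since $\widehat{\phi_Q}$ is supported in a ball of radius $R$, Plancherel's theorem gives
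\begin{equation}\label{2.15}
\sum_Q\|\phi_Qf_Q\|_2^2\lesssim\sum_\theta\int|f_\theta|^2\sum_{Q\sim\theta}|\phi_Q|^2\,dx .
\end{equation}

Fix a nonzero term on the right, and let $v$ be the direction of one frequency of $f_\theta$. Then all frequencies of $f_\theta$ lie in \eqref{2.7}. We return to the original coordinates, rotated as after \eqref{2.5}. By \eqref{2.11}, $v$ satisfies \eqref{2.5}, and $|\partial_1g(x_Q)-\mu|\lesssim\alpha$ for all $Q\sim\theta$. Each $x\in\R^n$ can be written uniquely as
$$
x=X(u)+s\,(1,0,\dots,0,\mu)+s'\,(0,\dots,0,1),
$$
and this change of variables has Jacobian one. By \eqref{2.3},
$$
|s|\lesssim|\partial_1g(x')-\mu|,\qquad s'=x_n-g(x')+O(s^2).
$$
So if $d\ge1$ and $x$ lies in the $d$-fold dilate of the $\alpha\times\dots\times\alpha\times\alpha^2$ box to which $\phi_Q$ is adapted, then $|x'-x_Q|+|s|\lesssim d\alpha$ and $|s'|\lesssim d^2\alpha^2$. As $\phi$ decays rapidly, it follows that
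$$
\sum_{Q\sim\theta}|\phi_Q(x)|^2\lesssim
\begin{cases}
(1+|s|/\alpha)^{-2}(1+|s'|/\alpha^2)^{-2},&|u|\le3r_0,\\
\alpha^3(1+|x|)^{-n-1},&|u|>3r_0.
\end{cases}
$$
In the first region we apply \eqref{2.6} to the translates of $f_\theta$, and in the second we use \eqref{2.2}. This bounds \eqref{2.15} by $C\alpha^3(1+\rho(R,E))\|f\|^2$. Together with \eqref{2.12} and \eqref{2.13}, this proves \eqref{2.8}.
\end{proof}

\section{Estimates on shadow boundaries}

In this section we prove Proposition~\ref{shadow}. Fix $v$ as in \eqref{2.5} and $f\in\cV(\la,E)$ with frequencies in \eqref{2.7}.

We use orthonormal coordinates $x=(t,y)$, $y=(u,z)$, where $t=x\cdot v$ and $z=v_1x_n-v_nx_1$. In these coordinates
$$
X(u)=(T(u),Y(u)),\quad Y(u)=(u,h(u)),\quad h(u)=v_1\min_{x_1}\bigl(g(x_1,u)-\mu x_1\bigr).
$$
Thus $Y$ parameterizes the silhouette of the graph seen from the direction $v$. The matrix $h''/v_1$ is a Schur complement of $g''$, so
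\begin{equation}\label{3.1}
\tfrac\kappa2I\le h''\le CI\quad\text{on }\R^{n-2}.
\end{equation}
For $|u|\le4r_0$ all derivatives of $T$ and $h$ are bounded, and $|X(u)|+|\nabla h(u)|\le Cr_0$. The constants here are independent of $r_0$.

Take a reduced basis $b_1,\dots,b_n$ of $\Lambda$, so that $\prod|b_i|\lesssim\det\Lambda$. The vectors $b_i/\lfloor|b_i|\rfloor$ have lengths in $[1,2]$, and they generate a lattice $\Lambda'\supset\Lambda$ of covolume $\approx1$. Let
$$
\cL=\{\ell:\ \ell\cdot\xi\in2\pi\Z\ \text{ for all }\xi\in\Lambda'\},
$$
and write $\ell=(\ell_t,\ell_y)$. The lattice $\cL$ has covolume $\approx1$, and its nonzero vectors have length at least $c_n>0$. In particular,
\begin{equation}\label{3.2}
\#\{\ell\in\cL:\ |\ell_t|\le S,\ |\ell_y|\le r\}\lesssim Sr^{n-1},\qquad S,r\gtrsim1.
\end{equation}
Let ${\mathcal C}$ be the set of nonzero $\ell\in\cL$ with $|\ell_y|\le r_0^{1/2}|\ell_t|$. Note that $|\ell_t|\gtrsim1$ on ${\mathcal C}$.

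The following lemma bounds the mass of $f$ on a part of the shadow boundary in terms of the returns of a grazing ray to that part.

\begin{lemma}\label{ret}
Suppose that
$$
1\le L\le\la/\max(R,E),\qquad\max(R^{-1},LR/\la)\le W\le1.
$$
Then for measurable $U\subset\{|u|\le3r_0\}$ and any $N$,
\begin{multline}\label{3.3}
\int_U|f(X(u))|^2du
\lesssim_N\frac{\|f\|^2}L\biggl(R+
\\
\sup_{u\in U}\sum_{\substack{\ell\in{\mathcal C}\\|\ell_t|\le2L}}
\min\Bigl(R,\frac{\la^{1/2}}{|\ell_t|^{1/2}}\Bigr)
\Bigl(1+\frac{\dist(Y(u)+\ell_y,Y(U))}W\Bigr)^{-N}\biggr).
\end{multline}
\end{lemma}

\begin{proof}
Write $\xi=(\xi_t,\eta)$. Since $R^3\le\la^2$, the frequencies of $f$ satisfy $|\eta|\le R$ and
$$
\xi_t-\la+|\eta|^2/2\la=O(E/\la+R^4/\la^3)=O(1/L).
$$
Choose a Schwartz function $\psi\ge0$ that is at least one on a large fixed interval about the origin, with $\check\psi(t)=\int\psi(s)e^{ist}ds$ supported in $[-1,1]$. Then
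$$
m(\xi)=e^{-|\eta|^2/R^2}\,\psi\bigl(L(\xi_t-\la+|\eta|^2/2\la)\bigr)
$$
is nonnegative, and $m\gtrsim1$ at the frequencies of $f$. By duality, it suffices to bound the norm on $L^2(U)$ of the self-adjoint operator $K$ with kernel
$$
\sum_{\xi\in\Lambda'+\xi_*}m(\xi)e^{i\xi\cdot(X(u)-X(\tilde u))}
=\frac{\pi^{\frac{n-1}2}}{\det\Lambda'}\sum_{\ell\in\cL}e^{-i\ell\cdot\xi_*}K_\ell(u,\tilde u).
$$
Here we have used Poisson summation, and
\begin{equation}\label{3.4}
K_\ell(u,\tilde u)=L^{-1}\check\psi(t/L)\,e^{i\la t}\,a^{-\frac{n-1}2}e^{-|y|^2/4a},
\end{equation}
where
$$
(t,y)=\ell+X(u)-X(\tilde u),\qquad a=R^{-2}+it/2\la.
$$
The last factor in \eqref{3.4} has modulus $\exp(-|y|^2/(2R|a|)^2)$. Also $|a|\ge R^{-2}$, and $R|a|\lesssim W$ on the support of $K_\ell$. Throughout we take $|u|,|\tilde u|\le4r_0$, and we use that $\la/R\ge R^{1/2}$.

If $\ell=0$, then $|t|\lesssim|u-\tilde u|\le|y|$, so $|y|/(R|a|)\gtrsim\min(R|y|,\la/R)$. Hence
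$$
|K_0|\lesssim L^{-1}\bigl(1+R^{n-1}(1+R|u-\tilde u|)^{-n}\bigr),
$$
and $K_0$ has norm $O(R/L)$.

If $\ell\ne0$ and $\ell\notin{\mathcal C}$, then $|y|\gtrsim|\ell|\gtrsim|t|$, since $r_0$ is small. So $|y|/(R|a|)$ is bounded below by constant multiples of both $|\ell|$ and $\min(R,\la/R)$. The sum of these kernels is therefore $O(1/L)$.

It remains to treat $\ell\in{\mathcal C}$, and we may assume that $|\ell_t|\le2L$. In this case
\begin{equation}\label{3.5}
t=\ell_t(1+O(r_0)),\qquad|y|\le Cr_0^{1/2}|t|,
\end{equation}
with constants independent of $r_0$. Also $R|a|\approx\sigma$, where $\sigma=R^{-1}+R|\ell_t|/\la\lesssim W$.

Let $\{\chi_q\}$ be a boundedly overlapping smooth partition of unity on $U$ at scale $W$, supported in $\{|u|\le4r_0\}$. We may assume that the support of each $\chi_q$ contains a point $u_q\in U$. We claim that for every $N$
\begin{equation}\label{3.6}
\|\chi_qK_\ell\chi_{\tilde q}\|_{L^2\to L^2}\lesssim_N
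\frac1L\min\Bigl(R,\frac{\la^{1/2}}{|\ell_t|^{1/2}}\Bigr)D^{-N},
\end{equation}
where $D=1+|\ell_y+Y(u_q)-Y(u_{\tilde q})|/W$. Summing \eqref{3.6} over $\tilde q$ and $\ell$ and applying Schur's test to the resulting block matrix gives \eqref{3.3}. The row and column sums obey the same bound because ${\mathcal C}=-{\mathcal C}$.

To prove \eqref{3.6}, note that on the support of the cutoffs the Gaussian factor has modulus $O(D^{-N}e^{-c|y|^2/\sigma^2})$. The integral of $e^{-c|y|^2/\sigma^2}$ in either $u$ or $\tilde u$ is $O(\sigma^{n-2})$. If $|\ell_t|\le\la/R^2$, then $|a|\approx R^{-2}$ and $\sigma\approx R^{-1}$, so \eqref{3.6} follows from Schur's test.

Suppose that $|\ell_t|>\la/R^2$, and put $P=\la/|\ell_t|\approx|a|^{-1}$. The factor $e^{i\la t}$ is a product of unimodular functions of $u$ and of $\tilde u$, so we may discard it. The remaining kernel is $L^{-1}P^{\frac{n-1}2}B\,e^{i\Psi}$, where
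$$
\Psi=p(t)|y|^2,\qquad p(t)=-\mathrm{Im}\,\frac1{4a},\qquad
|\partial^\beta B|\lesssim D^{-N}\sigma^{-|\beta|}e^{-c|y|^2/\sigma^2}.
$$
We have $|p(t)|\approx P$ and $|p^{(k)}(t)|\lesssim P|t|^{-k}$. By \eqref{3.5},
\begin{align*}
\partial_u\partial_{\tilde u}\Psi
&=-2p(t)\bigl(I+\nabla h(u)\otimes\nabla h(\tilde u)\bigr)+O\bigl(|y||p'|+|y|^2|p''|\bigr)
\\
&=-2p(\ell_t)\bigl(I+O(r_0^{1/2})\bigr).
\end{align*}
Since $t$ is a sum of a function of $u$ and a function of $\tilde u$, all higher derivatives of $\Psi$ that involve both variables are likewise $O(P)$. Consequently the $\tilde u$-gradient of $\Psi(u_1,\tilde u)-\Psi(u_2,\tilde u)$ has size $\approx P|u_1-u_2|$, and its higher $\tilde u$-derivatives are $O(P|u_1-u_2|)$. Integration by parts gives
\begin{multline*}
\Bigl|\int B(u_1,\tilde u)\overline{B(u_2,\tilde u)}\,e^{i(\Psi(u_1,\tilde u)-\Psi(u_2,\tilde u))}d\tilde u\Bigr|
\\
\lesssim D^{-2N}\sigma^{n-2}\bigl(1+\sigma P|u_1-u_2|\bigr)^{-n}.
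\end{multline*}
So the operator with kernel $Be^{i\Psi}$ has norm $O(D^{-N}P^{-\frac{n-2}2})$, which proves \eqref{3.6}.
\end{proof}

To obtain \eqref{2.9}, take $U=\{|u|\le3r_0\}$, $W=1$ and $L=\la/\max(R,E)$. By \eqref{3.2}, the sum in \eqref{3.3} is $O(\min(LR,(\la L)^{1/2}))$, as required.

We turn to \eqref{2.10}. Let $E=1$ and
\begin{equation}\label{3.7}
w=\e(R)^{\frac1{3n+12}},\quad\text{so that}\quad w\ge R^{-1/18}\ \text{ and }\ R^{3/2}/\la\le w^{3n+12}.
\end{equation}
We must show that
\begin{equation}\label{3.8}
\int_{|u|\le3r_0}|f(X(u))|^2\,du\lesssim(wR)^{1/2}\|f\|^2.
\end{equation}
By \eqref{2.9}, we may assume that $w$ is small. Minkowski's theorem then provides $\ell^0\in\cL$ with
\begin{equation}\label{3.9}
|\ell^0_y|\le w^3,\qquad1\lesssim\ell^0_t\lesssim w^{-3(n-1)}.
\end{equation}
Put $v_0=\ell^0/|\ell^0|$ and $\vartheta=|\ell^0_y|/\ell^0_t$. Thus $v_0$ is the direction of a periodic geodesic of $\R^n/\cL$, and $|v-v_0|\le\vartheta$. There are two cases.

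\medskip
\noindent\emph{Case 1: $\vartheta<w^{-7}R/\la$.}
Here we split $f$ into terms of the form \eqref{1.5}. By \eqref{3.7}, $\vartheta\le\la^{-2/27}$. The frequencies of $f$ satisfy $\xi\cdot v_0>0$ and $|\pi\xi|\lesssim w^{-7}R$, where $\pi$ is the projection onto $v_0^\perp$. Hence the numbers $\xi\cdot v_0$ lie in an interval of length $O(w^{-14}R^2/\la)$. They also lie in a translate of $2\pi|\ell^0|^{-1}\Z$. Therefore
\begin{equation}\label{3.10}
f(x)=\sum_{k=1}^Je^{is_kx\cdot v_0}F_k(\pi x),\qquad J\lesssim1+w^{-3n-11}R^2/\la,
\end{equation}
with $\sum\|F_k\|^2=\|f\|^2$.

The frequencies of $F_k$ lie in a translate of $\Lambda\cap v_0^\perp$. This is a lattice in $v_0^\perp$ whose nonzero vectors have length at least one. The squared lengths of these frequencies lie in $[\la^2-s_k^2,\la^2-s_k^2+1]$. So $F_k$ belongs to the $(n-1)$-dimensional class $\cV(\la_k,1)$, with $\la_k^2=\max(0,\la^2-s_k^2)$.

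After a rotation taking $v_0$ to $v$, the map $u\mapsto\pi X(u)$ differs from $Y$ by $O(\vartheta)$ in each $C^j$-norm on $\{|u|\le4r_0\}$. By \eqref{3.1}, it parameterizes a uniformly smooth and uniformly curved hypersurface of $v_0^\perp$, or a point if $n=2$. Proposition~\ref{main} in dimension $n-1$ therefore gives
$$
\int_{|u|\le3r_0}|F_k(\pi X(u))|^2\,du\lesssim\|F_k\|^2 .
$$
By the Cauchy--Schwarz inequality, the left side of \eqref{3.8} is $O(J\|f\|^2)$. By \eqref{3.7} and \eqref{3.10}, $J\lesssim1+wR^{1/2}\lesssim(wR)^{1/2}$. This proves \eqref{3.8} in the first case.

\medskip
\noindent\emph{Case 2: $\vartheta\ge w^{-7}R/\la$.}
Now translation by $\ell^0$ moves the silhouette in the direction $e=\ell^0_y/|\ell^0_y|=(e_u,e_z)$. We separate the points where $e$ is nearly tangent to the silhouette from the others. Put $j(u)=e_z-\nabla h(u)\cdot e_u$ and
$$
U_1=\{|u|\le3r_0:\ |j(u)|\le w\},\qquad U_2=\{|u|\le3r_0:\ |j(u)|>w\}.
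$$
We shall apply Lemma~\ref{ret} to these sets with different windows:
$$
(U,W)=(U_1,w)\ \text{ or }\ (U_2,w^3),\qquad L=W\la/R.
$$
By \eqref{3.7} its hypotheses hold in both cases. Let $b(r)=r$ for $U_1$ and $b(r)=r/w$ for $U_2$, so that in both cases
\begin{equation}\label{3.11}
b(r)=(wW)^{1/2}\,r/W .
\end{equation}

We claim that, for $W\le r\le1$, a line with direction $e$ meets the $r$-neighborhood of $Y(U)$ in a set covered by two intervals of length $O(b(r))$. Parameterize the line by arclength as $(u(s),z(s))$, and put $H(s)=z(s)-h(u(s))$. Then $H'(s)=j(u(s))$, and $H''\le-\kappa|e_u|^2/2$ by \eqref{3.1}. At a point of the line within distance $r$ of $Y(\tilde u)$, $\tilde u\in U$, we have
$$
|H(s)|\lesssim r,\qquad|H'(s)-j(\tilde u)|\lesssim r.
$$
If $U_1\ne\emptyset$, then $|e_z|\le w+Cr_0$, so $|e_u|\ge1/2$. Thus $|H'|\lesssim w+r\lesssim r$ confines $s$ to an interval of length $O(r)$. For $U_2$ and $r\le cw$, with $c$ small, we have $|H'|\ge w/2$ and $|H|\lesssim r$. As $H$ is concave, this confines $s$ to two intervals of length $O(r/w)$. For $U_2$ and $r>cw$ the claim is trivial.

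Fix $u\in U$, and let ${\mathcal N}(S,r)$ be the number of $\ell\in\cL$ with
$$
|\ell_t|\le S,\qquad\dist(Y(u)+\ell_y,Y(U))\le r.
$$
Suppose that $S\ge1/\vartheta$ and $W\le r\le1$. With each such $\ell$ associate the lattice points $\ell+k\ell^0$, $0\le k\le1/|\ell_y^0|$. They lie in a cylinder $\{|t|\le2S,\ |y|\le C\}$, which contains $O(S)$ points of $\cL$ by \eqref{3.2}. By the claim, each of its points arises from $O(1+b(r)/|\ell_y^0|)$ choices of $\ell$. Since $|\ell_y^0|\le w^3\le b(r)$, we conclude that
\begin{equation}\label{3.12}
{\mathcal N}(S,r)\lesssim S\bigl(|\ell_y^0|+b(r)\bigr)\lesssim S\,b(r).
\end{equation}
For $r\ge1$ we have ${\mathcal N}(S,r)\lesssim Sr^{n-1}$ by \eqref{3.2}. So by \eqref{3.11},
$$
{\mathcal N}(S,r)\lesssim S\,(wW)^{1/2}(r/W)^n,\qquad S\ge1/\vartheta,\quad r\ge W.
$$

Now split the sum in \eqref{3.3} dyadically in $|\ell_t|$ and in the distance, with $N=n+1$. Use \eqref{3.2} for $|\ell_t|\le1/\vartheta$ and the last bound for larger $|\ell_t|$. The sum is then
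$$
O\bigl(\la^{1/2}\vartheta^{-1/2}+(\la LwW)^{1/2}\bigr).
$$
Since $L=W\la/R$ and $\vartheta^{-1}\le w^7\la/R$, we obtain
$$
\int_U|f(X(u))|^2\,du\lesssim R^{1/2}\Bigl(\frac{R^{3/2}}{\la W}+\frac{w^{7/2}}W+w^{1/2}\Bigr)\|f\|^2 .
$$
As $W\ge w^3$, \eqref{3.7} shows that each term in parentheses is at most $w^{1/2}$. Adding the bounds for $U_1$ and $U_2$ gives \eqref{3.8}. This completes the proof of Proposition~\ref{shadow}, and hence of Theorem~\ref{thm1} and \eqref{1.4}. \qed

\section{Knapp examples tangent to $\Sigma$}

It remains to prove the $\Theta$-bounds in Theorem~\ref{thm2}. The hypotheses on $\delta$ imply that $\delta(\la)\approx\delta(\la_0)$ when $\la\approx\la_0$, so the following suffices.

\begin{proposition}\label{sharp}
Let $M=\R^n/\cL$ be a flat torus, and let $\Sigma$ and $\delta(\la)$ be as in Theorem~\ref{thm2}. For all large $\la_0$ there are $\la_1,\la_2\in[\la_0,\la_0+C]$ and nonzero $\Phi_i\in V_{[\la_i,\la_i+\delta(\la_i)]}$ such that, with $\delta=\delta(\la_0)$,
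$$
\frac{\|\Phi_1\|^2_{L^2(\Sigma)}}{\|\Phi_1\|^2_{L^2(M)}}\gtrsim(\la_0\delta)^{1/4},
\qquad
\frac{\|\Phi_2\|^2_{L^2(\Sigma)}}{\|\Phi_2\|^2_{L^2(M)}}\gtrsim\la_0^{1/3}\delta.
$$
\end{proposition}

\begin{proof}
By the discussion after \eqref{2.5}, the directions tangent to $\Sigma$ at interior points contain an open set. Lattice directions are dense. So there is a primitive $\ell^0\in\cL$ such that $v_0=\ell^0/|\ell^0|$ is tangent to $\Sigma$ at an interior point, which we take as the origin. Use orthonormal coordinates $(t,u,z)$ with $t$ along $v_0$ and $z$ normal to $\Sigma$ at the origin. Then $|z|\lesssim t^2+|u|^2$ on $\Sigma$ near this point.

Let $\Lambda$ be the frequency lattice of $M$. Both examples have the form $\Phi=\sum_{\xi\in{\mathcal A}}e^{ix\cdot\xi}$ with ${\mathcal A}\subset\Lambda$, so that $\|\Phi\|^2_{L^2(M)}\approx\#{\mathcal A}$.

The first is the Knapp example of \cite{GM} and \cite{HS}, placed on the periodic geodesic $\R v_0$. If $\la_0\delta$ is bounded, a single exponential will do. Otherwise take $\la_1\in2\pi|\ell^0|^{-1}\Z$, put $r=(\la_1\delta(\la_1))^{-1/2}$, and let
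$$
{\mathcal A}=\{\xi\in\Lambda:\ \xi\cdot v_0=\la_1,\ |\xi-\la_1v_0|\le r^{-1}\}.
$$
These frequencies lie in the required window. The hyperplane $\xi\cdot v_0=\la_1$ meets $\Lambda$ in a translate of a fixed lattice of rank $n-1$, so $\#{\mathcal A}\approx r^{1-n}$. We have $|\Phi_1|\ge\#{\mathcal A}/2$ within distance $r$ of $\R v_0$. This tube contains the part of $\Sigma$ where $|t|\le cr^{1/2}$ and $|u|\le cr$, which has area $\approx r^{n-3/2}$. So the first ratio is $\gtrsim r^{-1/2}$, as claimed.

For the second example, consider the region
$$
\xi_t>0,\quad|\xi_u|\le\la_0^{1/3},\quad|\xi_z|\le\la_0^{2/3},\quad\la_0\le|\xi|\le\la_0+C.
$$
If $C$ is large, it contains $\gtrsim\la_0^{n/3}$ points of $\Lambda$. By the pigeonhole principle, some window $[\la_2,\la_2+\delta(\la_2)]$ contains the lengths of a set ${\mathcal A}$ of $\gtrsim\delta\la_0^{n/3}$ of these points. On ${\mathcal A}$ we have $\xi_t=\la_0+O(\la_0^{1/3})$. Hence $|\Phi_2|\ge\#{\mathcal A}/2$ on the part of $\Sigma$ where $|t|,|u|\le c\la_0^{-1/3}$. This part has area $\approx\la_0^{-(n-1)/3}$, which gives the second bound.
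\end{proof}

\section{Remaining problems and related results}

The approach of Bourgain and Rudnick rests on the distribution of integer points on spheres. The only fact from number theory that drives our proof is the approximation \eqref{3.9}. This is why the result holds on all compact flat manifolds, and why Proposition~\ref{main} is uniform over lattices and their translates.

For $\delta=(\log\la)^{-1}$, the bound \eqref{1.4} is $\la^{1/6}(\log\la)^{-1/2}$. This agrees with the estimate of Park~\cite{Park} for curves of nonzero geodesic curvature in surfaces of nonpositive curvature. For $L^1$-norms and norms over tubes, the flat Knapp examples are already extremal for logarithmic windows \cite{HS}. For curved hypersurfaces they become extremal only when $\delta\lesssim\la^{-1/9}$.

We have not proved the lower bound $\|e_\la\|_{L^2(\Sigma)}\ge c\|e_\la\|_{L^2(M)}$ conjectured in \cite{BR2}. For this one must rule out cancellation between waves that cross $\Sigma$ in mirror image directions. Lemma~\ref{ret} ignores the relative phases of the terms $K_\ell$, so it gives no information on this point.

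We also do not prove \eqref{1.3} when the second fundamental form is indefinite or degenerate. A direction can then be tangent to its own shadow boundary, and the silhouette need not be smooth. It would be interesting to treat hypersurfaces of nonzero Gaussian curvature and any signature. The conjecture for all analytic hypersurfaces should require more arithmetic. For straight segments in ${\mathbb T}^2$ it is tied to the question of whether arcs of length $\la^{1/2}$ on circles of radius $\la$ contain a bounded number of lattice points (see \cite{BR2} and \cite{HZ}).

\end{document}
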